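# Sharp error bounds for monotone and convex polynomial problems, with a polynomial-time algorithm and the exact rate of cyclic projections

Claude

*Autonomous unpublished manuscript*

**Abstract.** The known Hölder error bounds for polynomial variational inequalities have exponents that decay exponentially with the dimension. For a monotone polynomial map of degree $d$ over a polyhedron, we prove that the sharp exponents are $1/d$ for the natural residual and $1/(d+1)$ for the gap, in every dimension. The constants have polynomial bit length. Consequently, one can decide solvability and approximate the least-norm solution *in distance* in polynomial time. We also determine the sharp exponents for convex piecewise polynomial functions and convex polynomial systems. This gives the exact worst-case rate of cyclic projections and answers a question of Borwein, Li and Yao.

## 1. Introduction

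Let $P=\{x\in\mathbb R^n:Bx\le b\}$ be nonempty. Let $F:\mathbb R^n\to\mathbb R^n$ be a polynomial map of degree at most $d$, where $d\ge1$. Assume that $F$ is monotone, that is, its *energy* satisfies
$$E(x,y):=\langle F(x)-F(y),x-y\rangle\ge0\qquad(x,y\in\mathbb R^n).$$
The variational inequality $\mathrm{VI}(F,P)$ has solution set
$$S=\{x\in P:\langle F(x),v-x\rangle\ge0\ \text{ for all }v\in P\}.$$
It includes convex polynomial programs, convex–concave polynomial games and monotone polynomial complementarity problems. Its *natural residual* is $\rho(x)=x-\operatorname{proj}_P(x-F(x))$.

We ask how far an approximate solution can be from an exact one, both here and for convex polynomial feasibility problems.

### Best previous results

**Variational inequalities.** For $d=1$, the exponent is $1$ for the natural residual (Robinson [20]) and $1/2$ for the gap (Mangasarian and Shiau [17]). For nonlinear polynomial maps, Pham and Nguyen [19] and Dinh and Pham [6] give explicit exponents without assuming monotonicity. These are built from $1/\big(k(3k-3)^{N-1}\big)$ with $k\ge d$ and $N\ge n$. I know of no better general exponent under monotonicity alone.

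**Algorithms.** Slot, Steurer and Wiedmer [23] gave the first polynomial-time algorithm for minimizing a convex polynomial over a polyhedron. Its guarantee is on the objective value. For monotone VIs on bounded sets, the ellipsoid method finds points of small gap (see [2]). Neither guarantee places the output near an exact solution, a distinction emphasized in [7].

**Convex functions.** G. Li [14, 15] proved the exponent $1/((d-1)^n+1)$ for convex and piecewise convex polynomials. Bolte, Nguyen, Peypouquet and Suter [3] deduced the Łojasiewicz exponent $1-1/((d-1)^n+1)$.

**Convex systems.** Put $\beta_n=\binom{n-1}{\lfloor (n-1)/2\rfloor}$. For systems of convex polynomial inequalities, Borwein, Li and Yao [4] proved the exponent
$$\max\Big\{\frac2{(2d-1)^n+1},\ \frac1{\beta_nd^n}\Big\},$$
and showed that one cannot exceed $d^{-n}$. For cyclic projections they obtained the rate $O(k^{-1/p})$ with $p=\min\{(2d-1)^n-1,\ 2\beta_nd^n-2\}$. They asked for the tight rate, already for quadratics. For quadratic systems, Wang and Pang [24] have an error bound in terms of a singularity degree.

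### New results

For rational data, let $\sigma$ be the input length, with coefficients in binary and exponents in unary. We take $n,d\le\sigma$.

**Theorem 1.** Let $R\ge1$, and suppose $S$ contains a point of norm at most $R$. There is a constant $C$ such that the following hold for $|x|\le R$.

(a) If $x\in P$, $r\in\mathbb R^n$ and $G=\sup_{v\in P}\langle F(x)-r,x-v\rangle$, then
$$\operatorname{dist}(x,S)\le C\big(|r|^{1/d}+G^{1/(d+1)}\big).$$

(b) $\operatorname{dist}(x,S)\le C|\rho(x)|^{1/d}$.

For rational data, $C\le(2R)^{\operatorname{poly}(\sigma)}$. The exponents are optimal for every odd $d$.

The usual gap is the case $r=0$.

**Theorem 2.** (a) If $\langle F(x_0),\cdot\rangle$ is bounded below on $P$ for some $x_0\in P$, then $S\ne\emptyset$.

(b) For rational data, whether $S\neq\emptyset$ can be decided in time $\operatorname{poly}(\sigma)$. If $S\neq\emptyset$, the least-norm solution $x^\dagger$ satisfies $|x^\dagger|\le2^{\operatorname{poly}(\sigma)}$.

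(c) In that case, a rational $x\in P$ with $|x-x^\dagger|\le\varepsilon$ can be computed in time $\operatorname{poly}(\sigma,\log(1/\varepsilon))$.

Monotonicity is a promise on the input, and $P$ may be unbounded. For $P=\mathbb R^n_+$, part (a) says that a feasible complementarity problem is solvable. This is classical for monotone affine maps and false for general monotone maps [18].

**Theorem 3.** Let $f:\mathbb R^n\to\mathbb R\cup\{+\infty\}$ be convex. Suppose its domain is a finite union of polyhedra, on each of which $f$ agrees with a polynomial of degree at most $d$. If $M=\operatorname{argmin}f\neq\emptyset$, there is $c>0$ such that
$$f(x)-\min f\ge c\min\{\operatorname{dist}(x,M),\operatorname{dist}(x,M)^d\}\qquad(x\in\mathbb R^n).$$
Hence $f$ has Łojasiewicz exponent $1-1/d$ on every sublevel set.

**Theorem 4.** Let $g_1,\dots,g_N$ be convex polynomials on $\mathbb R^n$ of degree at most $d$, with $d\ge2$ even. Suppose at most $\nu$ of them are non-affine. Split the inequalities $g_i\le0$ into groups defining sets $X_1,\dots,X_m$, and suppose $Z=\bigcap_jX_j\ne\emptyset$. Put
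$$\omega(x)=\max_i[g_i(x)]_+,\qquad \ell=\min\{n-1,\nu\},\qquad D=d^\ell.$$

(a) On bounded sets, $\operatorname{dist}(x,Z)\le C\,\omega(x)^{1/d^{\min\{n,\nu\}}}$.

(b) On bounded sets, $\operatorname{dist}(x,Z)\le C\max_j\operatorname{dist}(x,X_j)^{1/D}$.

(c) Cyclic projections onto $X_1,\dots,X_m$ converge at rate $O(k^{-1/(2D-2)})$ if $\ell\ge1$, and linearly if $\ell=0$.

These exponents are optimal for all $n,d,\nu$ and all $m\ge2$. In (c), a single trajectory attains the sublinear rate.

Non-affine convex polynomials have even degree, so evenness is no restriction. For $n\ge2$, the exact worst-case rate is therefore $k^{-1/(2d^{n-1}-2)}$. For quadratics it is $k^{-1/(2^n-2)}$.

### Origin of the method

The starting point is the work of Y. Li, Chen and Jin [16] on certifying the total cost of a traffic equilibrium. They bound the energy by a gap plus a residual term. They then replace strong monotonicity by comparing the unknown secant slope, between the computed and exact solutions, with a known *average* slope. Their comparison works link by link and requires separable costs.

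We prove such a comparison for nonseparable, nonsymmetric polynomial maps. The average slope becomes the symmetrized Jacobian averaged over a cube. The main new step is Lemma 5, which transfers a secant bound from one line to any parallel line.

For gradient maps, the splitting in Lemma 6(a) and quadratic growth at infinity are known [1, 23]. One-variable growth estimates for convex polynomials are classical [5]. The induction in Theorem 4(a) follows the reduction scheme of [4, 24].

## 2. Standard tools

Let $p$ be a univariate polynomial of degree at most $d$ that is nondecreasing on $[0,t]$. Apply the inequalities of Markov and Chebyshev to $p-\frac12(p(0)+p(t))$ on $[0,t]$. They give
$$p'(\tau)\le \frac{d^2}{t}\,\big(p(t)-p(0)\big)\qquad(0\le\tau\le t),\tag{1}$$
$$\max_{[-s,s]}p-\min_{[-s,s]}p\le\Big(\frac{6s}t\Big)^d\big(p(t)-p(0)\big)\qquad(s\ge t).\tag{2}$$

**Hoffman's bound** [10; 22, Ch. 10]. For every matrix $\mathcal M$ there is $H$ such that, whenever the system $\mathcal Mz\le h$ is feasible, every $z$ lies within $H\,|[\mathcal Mz-h]_+|$ of its solution set. The constant $H$ does not depend on the real vector $h$. For rational $\mathcal M$, we may take $\log H$ polynomial in the size of $\mathcal M$. Also, the set of $h$ for which the system is feasible is closed.

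**LP duality.** If $x\in P$ and $G=\sup_{v\in P}\langle \bar c,x-v\rangle$ is finite, there is $\mu\ge0$ with
$$\bar c+B^\top\mu=0,\qquad\langle\bar c,x\rangle+\langle b,\mu\rangle=G.\tag{3}$$

In Sections 3–5, the letters $c,C$ denote positive constants depending only on the data and $R$. For rational data they satisfy $C,1/c\le(2R)^{\operatorname{poly}(\sigma)}$, with a universal polynomial. Bounds and Lipschitz constants for $F$ on balls of radius $O(R+n)$ are of this kind.

## 3. The energy inequality

**Lemma 5 (secant transfer).** Let $F$ be any monotone map on $\mathbb R^n$. Let $y,z,u\in\mathbb R^n$, $s\ge1$ and $z'=2y-z-u/2$. Suppose $|\langle F(p),y-p\rangle|\le\Gamma$ for $p\in\{z,z+u,z'\}$. Then
$$\langle F(z+u)-F(z),u\rangle\le2\langle F(y+su)-F(y-su),u\rangle+\frac{4\Gamma}s.$$

*Proof.* Put $y_\pm=y\pm su$. Add the inequalities $\langle F(p),q-p\rangle\le\langle F(q),q-p\rangle$ for the four pairs
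$$(p,q)=(z+u,y_+),\quad(z',y_+),\quad(z,y_-),\quad(z',y_-).$$
The left sides sum to at least $s\langle F(z+u)-F(z),u\rangle-4\Gamma$. The right sides sum to $(2s-\frac12)\langle F(y_+)-F(y_-),u\rangle$. The last inner product is nonnegative, so dividing by $s$ proves the claim. ∎

Let $F'$ be the Jacobian of our polynomial map, and define
$$J(x)=\tfrac12\big(F'(x)+F'(x)^\top\big)\succeq0,\qquad Q=\int_{[0,1]^n}J(x)\,dx,\qquad L=\ker Q,\qquad A=F'(0).$$
Let $\Pi$ be the orthogonal projector onto $L^\perp$. For rational data, $Q$ is computed in polynomial time by integrating monomials. Thus $\Pi$ is rational and computable in polynomial time, and the positive eigenvalues of $Q$ are at least $2^{-\operatorname{poly}(\sigma)}$.

**Lemma 6.** (a) For all $x,y$,
$$F(x)=F(\Pi x)+A(I-\Pi)x,\qquad E(x,y)=E(\Pi x,\Pi y),$$
$$(I-\Pi)F(x)=(I-\Pi)\big(F(0)+Ax\big).$$

(b) If $|y|\le R$, $x\in\mathbb R^n$ and $t=|\Pi(x-y)|$, then
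$$E(x,y)\ge c\min\{t^2,t^{d+1}\}.$$

*Proof.* (a) Let $u\in L$. The nonnegative polynomial $u^\top J(x)u$ has integral zero over the cube, so it vanishes identically. Since $J\succeq0$, we get $Ju\equiv0$.

Put $h=\langle F,u\rangle$. Then $\partial_uF=-\nabla h$ and $\partial_uh=0$, so $\partial_u^2F=0$. It follows that
$$F(x+su)=F(x)-s\nabla h(x),\qquad J(x+su)=J(x)-s\nabla^2h(x).$$
The last matrix is positive semidefinite for every real $s$, which forces $\nabla^2h=0$.

So $h$ is affine for each $u\in L$, which is the third identity. Also $\partial_uF$ is the constant $Au$, which gives the first. Finally, $J$ annihilates $L$ and is invariant under translation by $L$. The second identity then follows from
$$E(x,y)=\int_0^1(x-y)^\top J\big(y+\tau(x-y)\big)(x-y)\,d\tau.$$

(b) By (a), we may assume $y\in L^\perp$ and $x=y+tu$, where $t>0$ and $u\in L^\perp$ is a unit vector. The polynomial
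$$\varphi(\tau)=\langle F(y+\tau u)-F(y),u\rangle$$
is nondecreasing, with $\varphi(0)=0$ and $E(x,y)=t\varphi(t)$.

Let $q$ be the minimum of $1$ and the least positive eigenvalue of $Q$. Since $u^\top Qu\ge q$, some $z\in[0,1]^n$ has $u^\top J(z)u\ge q$. By (1),
$$\langle F(z+u)-F(z),u\rangle\ge q/d^2.$$
Lemma 5 applies with some $\Gamma\in[1,C]$ that is independent of $y,z,u$. Taking $s=8\Gamma d^2/q$ gives
$$\varphi(s)-\varphi(-s)\ge\frac q{4d^2}.$$
For $t\le1$, (2) now yields $\varphi(t)\ge c_0t^d$, where $c_0=q/(4d^2(6s)^d)$.

For $t\ge1$, note that $\varphi'$ takes the value $\varphi(1)\ge c_0$ somewhere in $[0,1]$. So (1) yields $\varphi(t)\ge c_0t/d^2$. The constant $c=c_0/d^2$ has the required size. ∎

## 4. Proof of Theorem 1

Put $e(w)=E(w,0)$. By Lemma 6(a),
$$\langle F(x),x\rangle=\langle F(0),x\rangle+e(\Pi x).$$
For $w\in L^\perp$, consider the following *linear* system in $(x,\mu)$:
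$$\Sigma(w):\qquad\begin{cases}Bx\le b,\quad\mu\ge0,\quad\Pi x=w,\\ A(I-\Pi)x+B^\top\mu=-F(w),\\ \langle F(0),x\rangle+\langle b,\mu\rangle\le-e(w).\end{cases}$$
By LP duality and Lemma 6(a), a point $x$ lies in $S$ and has $\Pi x=w$ exactly when $(x,\mu)$ solves $\Sigma(w)$ for some $\mu$.

Only the right-hand side of $\Sigma(w)$ depends on $w$. Its Hoffman constant is therefore at most $C$, even when $w$ is irrational.

**Part (a).** Let $x^*$ be a nearest point of $S$ to $x$. Put $\Delta=|x-x^*|\le2R$, $w=\Pi x^*$ and $t=|\Pi x-w|$. We may assume $|r|\le1$ and $G\le1$.

Since $x^*\in S$,
$$E(x,x^*)\le\langle F(x),x-x^*\rangle\le G+|r|\Delta.$$
This is the energy bound used in [16]. As $t\le2R$ and $E$ is symmetric, Lemma 6(b) gives
$$t^{d+1}\le C\,(G+|r|\Delta).\tag{4}$$

Take $\mu$ from (3) with $\bar c=F(x)-r$. Then
$$A(I-\Pi)x+B^\top\mu+F(w)=r+F(w)-F(\Pi x),$$
$$\langle F(0),x\rangle+\langle b,\mu\rangle+e(w)=G+\langle r,x\rangle+e(w)-e(\Pi x).$$
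So $(x,\mu)$ violates the feasible system $\Sigma(w)$ by at most $C(t+|r|+G)$. Hoffman's bound and (4) give
$$\Delta\le C_1\Big((|r|\Delta)^{1/(d+1)}+G^{1/(d+1)}+|r|\Big).$$
One of the three terms in parentheses is at least $\Delta/(3C_1)$. If it is the first, then $\Delta^d\le(3C_1)^{d+1}|r|$. In the other two cases the claim is immediate.

**Part (b).** We may assume that $\rho=\rho(x)$ has norm at most $1$. Put $\bar x=x-\rho\in P$. The projection inequality says that $\langle F(x)-\rho,\bar x-v\rangle\le0$ for all $v\in P$. So (a), with radius $R+1$, applies at $\bar x$ with $G=0$ and $r=F(\bar x)-F(x)+\rho$. Since $|r|\le C|\rho|$, part (b) follows.

**Optimality.** For odd $d$, take $F(x)=x^d$ and $P=[0,1]$, so $S=\{0\}$. For $x\in P$ we have $\rho(x)=x^d$. The choice $r=0$ gives $G=x^{d+1}$, and the choice $r=x^d$ gives $G=0$. ∎

**Remark.** Monotonicity on $P$ alone does not suffice. Let $g_1=x_1^2$ and $g_i=x_i^2-x_{i-1}$ for $2\le i\le n$. The quadratic map
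$$F(x,\mu)=\Big(\sum_i\mu_i\nabla g_i(x),\,-g(x)\Big)$$
is monotone on $P=\mathbb R^n\times\mathbb R_+^n$. The origin is a solution, and every solution has $x=0$. At $\mu=0$ and $x_i=t^{2^{n-i}}$ with $t>0$, the natural residual has norm $t^{2^n}$, while the distance to $S$ is at least $t$.

## 5. Proof of Theorem 2

For $0<\lambda\le1$, the map $F_\lambda=F+\lambda I$ is continuous and strongly monotone. So $\mathrm{VI}(F_\lambda,P)$ has a unique solution $x_\lambda$ [8, Thm. 2.3.3]. The set $S$ is closed and convex by monotonicity.

### Solvability and the solution bound

We show that $S\ne\emptyset$ if and only if the following linear system is feasible:
$$Bx_0\le b,\qquad\mu_0\ge0,\qquad(I-\Pi)\big(F(0)+Ax_0+B^\top\mu_0\big)=0.\tag{5}$$
By Lemma 6(a), the last equation says that $v_0:=F(x_0)+B^\top\mu_0$ lies in $L^\perp$. By (3), system (5) is feasible under the hypothesis of Theorem 2(a), and in particular when $S\neq\emptyset$.

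Conversely, let $(x_0,\mu_0)$ solve (5). For rational data, choose it of polynomial size. Put
$$\kappa=\langle\mu_0,b-Bx_0\rangle,\qquad t_\lambda=|\Pi(x_\lambda-x_0)|.$$
Then $\langle F(x_0),x_\lambda-x_0\rangle\ge-|v_0|t_\lambda-\kappa$. Combining this with $\langle F_\lambda(x_\lambda),x_\lambda-x_0\rangle\le0$ gives
$$E(x_\lambda,x_0)+\tfrac\lambda2|x_\lambda|^2\le|v_0|t_\lambda+\kappa+\tfrac12|x_0|^2.$$
By Lemma 6(b) with $R=1+|x_0|$, the energy is at least $ct_\lambda^2$ when $t_\lambda\ge1$. Hence $t_\lambda\le C$ and $\lambda|x_\lambda|^2\le C$, uniformly in $\lambda$. In particular, $\lambda x_\lambda\to0$ as $\lambda\to0$.

By (3), there is $\mu_\lambda\ge0$ with
$$F(x_\lambda)+B^\top\mu_\lambda=-\lambda x_\lambda,\qquad\langle F(x_\lambda),x_\lambda\rangle+\langle b,\mu_\lambda\rangle=-\lambda|x_\lambda|^2\le0.$$
So $\Sigma(\Pi x_\lambda)$ is feasible after its right-hand side is perturbed by $-\lambda x_\lambda$.

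Along some sequence $\lambda\to0$, we have $\Pi x_\lambda\to w$ with $|w|\le C$. Feasible right-hand sides form a closed set, so $\Sigma(w)$ is feasible. Hoffman's bound at the origin gives a solution of norm at most $C$, which is $2^{\operatorname{poly}(\sigma)}$ for rational data.

Feasibility of (5) is decidable in polynomial time [11]. This proves (a) and (b).

### Reduction to a strongly monotone problem

Assume that $\varepsilon\le1$ is a power of $2$, and fix $R=2^{\operatorname{poly}(\sigma)}\ge|x^\dagger|$. Adding the variational inequalities for $x_\lambda$ and $x^\dagger$ gives $\langle x_\lambda,x^\dagger-x_\lambda\rangle\ge0$. Hence $|x_\lambda|\le|x^\dagger|$.

Let $x^*$ be the point of $S$ nearest to $x_\lambda$. Since $\langle x^\dagger,x^*-x^\dagger\rangle\ge0$,
$$|x_\lambda-x^\dagger|^2\le2\langle x^\dagger,x^\dagger-x_\lambda\rangle\le2\langle x^\dagger,x^*-x_\lambda\rangle\le2R\operatorname{dist}(x_\lambda,S).$$
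By Theorem 1(a) with $r=-\lambda x_\lambda$ and $G=0$, the right side is at most $C\lambda^{1/d}$. So a choice $\lambda=2^{-\operatorname{poly}(\sigma)}\varepsilon^{2d}$ ensures $|x_\lambda-x^\dagger|\le\varepsilon/2$.

### Computing $z=x_\lambda$

Let $P'=P\cap[-R,R]^n$, so that $z$ solves $\mathrm{VI}(F_\lambda,P')$. Let $\Lambda=2^{\operatorname{poly}(\sigma)}$ bound both $|F_\lambda|$ and its Lipschitz constant on $P'$. For $x\in P'$, put $\rho'(x)=x-\operatorname{proj}_{P'}(x-F_\lambda(x))$. We have the standard bounds
$$\frac{|\rho'(x)|}{3\Lambda}\le|x-z|\le\frac{2\Lambda}\lambda|\rho'(x)|.\tag{6}$$
The first follows from nonexpansiveness of projections. For the second, add the projection inequality to the variational inequality for $z$. This gives $\langle F_\lambda(x)-F_\lambda(z)-\rho',\,z-x+\rho'\rangle\ge0$, and so $\lambda|x-z|^2\le(\Lambda+1)|\rho'|\,|x-z|$.

Set $\eta=\lambda\varepsilon/(4\Lambda)$ and $\beta=\lambda\eta^2/(18\Lambda^3)$. Let $\mathcal B$ be the ball of radius $\beta$ around $z$. Given a rational query $w$, compute $x=\operatorname{proj}_{P'}(w)$ and $\rho'(x)$ exactly. This takes polynomial time by convex quadratic programming [12]. Then apply the first applicable case.

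1. If $|\rho'(x)|\le\eta$, stop and output $x$. By (6), $|x-z|\le\varepsilon/2$.
2. If $|w-x|>\beta$, return $a=w-x$. For $y\in\mathcal B$ we have $\langle a,y-w\rangle\le\beta|a|-|a|^2<0$.
3. Otherwise return $a=F_\lambda(x)$. By (6), $\langle a,x-z\rangle\ge\lambda|x-z|^2>2\Lambda\beta$. So again $\langle a,y-w\rangle<0$ for $y\in\mathcal B$.

Until it stops, this procedure separates every query from $\mathcal B$, which lies in the ball of radius $R+1$ around the origin. Given such answers, the central-cut ellipsoid method [9, Thm. 3.2.1] produces, in polynomial bit complexity, an ellipsoid containing $\mathcal B$ of volume at most $(\beta/n)^n$.

That is less than the volume of $\mathcal B$. So case 1 must occur within this time, which proves (c). ∎

## 6. Proof of Theorem 3

From now on, constants are not tracked in terms of bit size. Assume $\min f=0$.

It suffices to prove $f\ge c\operatorname{dist}(\cdot,M)^d$ within some fixed positive distance of $M$. Convexity along the segment to the nearest point of $M$ then gives linear growth farther out.

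**One piece.** Suppose the domain is a single polyhedron $P$, and write $f$ also for the polynomial. It vanishes on the convex set $M$, hence on $V=\operatorname{aff}M$. So $M=P\cap V$ is a polyhedron. Translate so that $0$ is in its relative interior. Write $M=M_0+K$, with $M_0$ a polytope and $K$ the recession cone, and put $W=\operatorname{span}K$.

For $x\in P$, $u\in K$, $t\ge0$ and $0<\theta<1$, we have $tu/\theta\in M$. Hence $f((1-\theta)x+tu)\le(1-\theta)f(x)$. Letting $\theta\to0$ gives $0\le f(x+tu)\le f(x)$, so this polynomial in $t$ is constant.

Thus $\partial_uf$ vanishes on $P$, and hence on $\operatorname{aff}P$. It follows that the polynomial $f$ is $W$-invariant and convex on $P+W$.

Let $T$ be the cone generated by $P$. It is polyhedral and contains $V$. Choose $\tau\in(0,1]$ such that, on the closed ball of radius $\tau$ around $0$, the set $P$ agrees with $T$ and $M$ agrees with $V$.

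Let $x\in P$ with $0<\operatorname{dist}(x,M)\le1$. Write $x=u+v+w$, where $u\in W$, $v\in V$, $0\neq w\in V^\perp$ and $|v|\le R_0$. Here $R_0\ge1$ depends only on $M_0$. Note that $w\in T$.

Put $\theta=\tau/(2R_0)$. The point $\bar v=-\theta v/(1-\theta)$ lies in $M$, and $\theta w=\theta(v+w)+(1-\theta)\bar v$. Therefore
$$f(\theta w)\le\theta f(v+w)=\theta f(x).$$
The polynomial $p(t)=f(tw/|w|)$ is nondecreasing on $[0,\tau]$, with $p(0)=0$. By compactness,
$$p(\tau)\ge\min\{f(y):y\in T\cap V^\perp,\ |y|=\tau\}>0.$$
Now (2) gives $f(\theta w)\ge c|w|^d$. Hoffman's bound gives $\operatorname{dist}(x,M)\le C|w|$, which finishes this case.

**Several pieces.** Apply the first case to each piece $P$ that meets $M$, using $\operatorname{dist}(x,M\cap P)\ge\operatorname{dist}(x,M)$. That case also shows that $M$ is a finite union of polyhedra. Disjoint polyhedra are at positive distance, so the remaining pieces stay a fixed positive distance from $M$. This proves the inequality.

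Finally, for $\xi\in\partial f(x)$ with $x$ in a fixed sublevel set,
$$f(x)\le|\xi|\operatorname{dist}(x,M)\le C|\xi|f(x)^{1/d}.$$
This is the Łojasiewicz inequality with exponent $1-1/d$. ∎

The function $|x|^d$ on $\mathbb R$ shows that the exponent is optimal.

## 7. Proof of Theorem 4

All estimates below are on bounded sets, where lowering an exponent only weakens a bound.

### A dichotomy

Let $V\supseteq Z$ be an affine subspace. Let $I$ index the $g_i$ that are non-affine on $V$, and let $P_V=\{x\in V:g_i(x)\le0\text{ for }i\notin I\}$.

*Case 1: some $x_0\in P_V$ and $\gamma>0$ satisfy $g_i(x_0)\le-\gamma$ for all $i\in I$.* This includes $I=\emptyset$.

For $x\in V$, let $x'$ be its projection onto $P_V$. Hoffman's bound gives $|x-x'|\le C\omega(x)$, so $\omega(x')\le C\omega(x)$. With $\theta=\omega(x')/(\omega(x')+\gamma)$, the point $(1-\theta)x'+\theta x_0$ lies in $Z$. Hence $\operatorname{dist}(x,Z)\le C\omega(x)$.

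*Case 2: there is no such point.* The theorem of the alternative [21, Thm. 21.2] gives $\lambda_i\ge0$, with $\lambda_j>0$ for some $j\in I$, such that
$$h=\sum_i\lambda_ig_i\ge0\quad\text{on }V.$$
The set $V'=\{x\in V:h(x)=0\}$ is convex and contains $Z$. It is an affine subspace because $h$ is a polynomial.

On $V'$, the function $\lambda_jg_j=-\sum_{i\ne j}\lambda_ig_i$ is both convex and concave. So $g_j$ is affine on $V'$, and $V'\ne V$. Theorem 3, applied to $h$ on $V$, gives
$$\operatorname{dist}(x,V')\le Ch(x)^{1/d}\le C\omega(x)^{1/d}\qquad(x\in V).\tag{7}$$

### Part (a)

We prove by induction on $\dim V$ that
$$\operatorname{dist}(x,Z)\le C\,\omega(x)^{1/d^{\min\{\dim V,\,|I|\}}}\qquad(x\in V).\tag{8}$$
Case 1, which includes $\dim V=0$, is immediate. In Case 2, let $x'$ be the projection of $x$ onto $V'$. By (7), both $|x-x'|$ and $\omega(x')$ are at most $C\omega(x)^{1/d}$. Passing to $V'$ lowers both $\dim V$ and $|I|$, so the induction hypothesis at $x'$ gives (8). Taking $V=\mathbb R^n$ proves (a).

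### Part (b)

If a non-affine $g_i$ has a polyhedral set $\{g_i\le0\}$, replace it by affine inequalities. This leaves the sets $X_1,\dots,X_m$ unchanged and does not increase $\nu$. For the new system, local Lipschitz continuity gives $\omega(x)\le C\max_j\operatorname{dist}(x,X_j)$.

Apply the dichotomy with $V=\mathbb R^n$. Case 1 gives a linear bound. In Case 2, we show that the first step removes *two* dimensions.

Let $V''=\{x\in V':g_j(x)=0\}$, which is an affine subspace. Since $h\ge0$ and $\lambda_j>0$, we have $|g_j(x)|\le C\omega(x)$. In particular, $Z\subseteq V''$. By (7), the projection $x'$ of $x$ onto $V'$ satisfies $|g_j(x')|\le C\omega(x)^{1/d}$. As $g_j$ is affine on $V'$,
$$\operatorname{dist}(x,V'')\le C\omega(x)^{1/d}.$$

Suppose $V''$ were a hyperplane. A finite convex function that is constant on a hyperplane is constant on every parallel hyperplane. Then $g_j$ would depend on a single linear form, and $\{g_j\le0\}$ would be polyhedral. We have excluded this.

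Hence $\dim V''\le n-2$, and at most $\nu-1$ constraints are non-affine on $V''$. Project onto $V''$ and apply (8). The resulting exponent is $d^{-1-\min\{n-2,\nu-1\}}=1/D$.

### Part (c): upper bound

This step is the standard Fejér argument, as in [4]. Let $z_k$ be the iterate after $k$ cycles, and put $\Delta_k=\operatorname{dist}(z_k,Z)$. No projection increases the distance to a point of $Z$, so the iterates are bounded.

Let $\delta_1,\dots,\delta_m$ be the step lengths in the next cycle. The projection inequality gives $\sum_j\delta_j^2\le\Delta_k^2-\Delta_{k+1}^2$. Also $\max_j\operatorname{dist}(z_k,X_j)\le\sum_j\delta_j$. By (b),
$$\Delta_k^2-\Delta_{k+1}^2\ge c\,\Delta_k^{2D}.$$
For $D=1$ this is linear convergence. For $D>1$, as long as $\Delta_{k+1}>0$, convexity of $u\mapsto u^{1-D}$ gives
$$\Delta_{k+1}^{2-2D}-\Delta_k^{2-2D}\ge(D-1)c.$$
So $\Delta_k=O(k^{-1/(2D-2)})$. All later iterates lie within $\Delta_k$ of $\operatorname{proj}_Z(z_k)$. They therefore converge to a limit within $2\Delta_k$ of $z_k$.

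### Optimality

For (a), use the example of [4], which was inspired by Kollár [13]. With $p=\min\{n,\nu\}\ge1$, take $x_1^d\le0$ and $x_i^d\le x_{i-1}$ for $2\le i\le p$. At $x_i=t^{d^{p-i}}$ with $t>0$, the violation is $t^{d^p}$ and the distance is at least $t$.

For (b) and (c), let $\ell\ge1$. It suffices to construct one slow trajectory for two sets in $\mathbb R^{\ell+1}$. We may then add unused coordinates and copies of the whole space. A better exponent in (b) would contradict this trajectory, by the upper-bound argument.

Use coordinates $x_0,\dots,x_\ell$, and set
$$K_0=\{x_0\le0\},\qquad K_i=\{x_i^d\le x_{i-1}\}\quad(1\le i\le\ell).$$
Let $X_1$ be the intersection of the $K_i$ with $i$ even, and $X_2$ the intersection of those with $i$ odd. Then $X_1\cap X_2=\{0\}$. Constraints of equal parity involve disjoint coordinates, so each projection splits into planar or scalar projections.

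**The planar projection.** For $u,v\ge0$, let $\Phi(u,v)$ be the unique $a\ge0$ with
$$a+d\,a^{d-1}[a^d-u]_+=v.$$
The function $\Phi$ is nondecreasing in both arguments, and $0<\Phi(u,v)\le v$ for $v>0$. If $u\le v^d$, then $a^d\ge u$. In that case the KKT conditions show that the projection of $(u,v)$ onto $\{(u',v'):v'^d\le u'\}$ is $(a^d,a)$.

**The trajectory.** Put $a_{0,k}=0$ for $k\ge0$, and $a_{i,0}=1$ for $1\le i\le\ell$. Define recursively
$$y_{i,k}=a_{i+1,k}^d\quad(0\le i<\ell),\qquad y_{\ell,k}=a_{\ell,k},$$
$$a_{i,k}=\Phi(a_{i-1,k},\,y_{i,k-1})\qquad(k\ge1,\ 1\le i\le\ell).$$
We have $a_{i,1}\le1$. Since $\Phi$ is monotone, induction shows that every $a_{i,k}$ and $y_{i,k}$ is nonincreasing in $k$. Next,
$$a_{i-1,k}\le a_{i,k}^d\qquad(1\le i\le\ell).\tag{9}$$
This holds for $k=0$. If it holds for $k-1$, then
$$a_{i-1,k}\le a_{i-1,k-1}\le a_{i,k-1}^d\le y_{i,k-1}^d.$$
This proves (9) for $k$. It also shows that projection onto $K_i$ acts on coordinates $i-1,i$ by
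$$(a_{i-1,k},\,y_{i,k-1})\longmapsto(y_{i-1,k},\,a_{i,k}).\tag{10}$$

For $j\ge\ell$, define $x^{(j)}$ by
$$x^{(j)}_i=\begin{cases}a_{i,(j-i)/2}&\text{if }j-i\text{ is even},\\ y_{i,(j-i-1)/2}&\text{if }j-i\text{ is odd}.\end{cases}$$
By (10), $x^{(j+1)}$ is the projection of $x^{(j)}$ onto the intersection of the $K_i$ with $i\equiv j+1\pmod2$. At the two ends, projection onto $K_0$ sets $x_0=0$, and an untouched last coordinate is consistent because $y_{\ell,k}=a_{\ell,k}$. So $(x^{(j)})$ is a trajectory of alternating projections between $X_1$ and $X_2$.

**Its speed.** Put $t_k=a_{\ell,k}>0$. Fix $k\ge1$, and let $\lambda_i=a_{i,k}^d-a_{i-1,k}\ge0$. The definition of $\Phi$ says
$$y_{i,k-1}-a_{i,k}=d\,a_{i,k}^{d-1}\lambda_i.$$
For $i<\ell$, monotonicity in $k$ therefore gives
$$\lambda_{i+1}=y_{i,k}-a_{i,k}\le d\,a_{i,k}^{d-1}\lambda_i.$$
By (9), $a_{i,k}\le t_k^{d^{\ell-i}}$, and so $\lambda_1\le t_k^D$. Since $\sum_{i=1}^\ell(d-1)d^{\ell-i}=D-1$,
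$$t_{k-1}-t_k\le\lambda_1\prod_{i=1}^\ell d\,a_{i,k}^{d-1}\le D\,t_k^{2D-1}.$$
The mean value theorem gives $t_k^{2-2D}-t_{k-1}^{2-2D}\le2D(D-1)$. As $t_0=1$,
$$|x^{(\ell+2k)}|\ge t_k\ge\big(1+2D(D-1)k\big)^{-1/(2D-2)}.$$
This matches the upper bound. ∎

## References

1. A. A. Ahmadi, A. Chaudhry, J. Zhang, Higher-order Newton methods with polynomial work per iteration, *Adv. Math.*, 2024.
2. I. Anagnostides, G. Farina, T. Sandholm, B. H. Zhang, A polynomial-time algorithm for variational inequalities under the Minty condition, preprint, 2025.
3. J. Bolte, T. P. Nguyen, J. Peypouquet, B. W. Suter, From error bounds to the complexity of first-order descent methods for convex functions, *Math. Program.*, 2017; arXiv:1510.08234.
4. J. M. Borwein, G. Li, L. Yao, Analysis of the convergence rate for the cyclic projection algorithm applied to basic semialgebraic convex sets, *SIAM J. Optim.*, 2014; arXiv:1304.7965.
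5. J. Bruna, A. Nagel, S. Wainger, Convex hypersurfaces and Fourier transforms, *Ann. of Math.*, 1988.
6. B. V. Dinh, T.-S. Pham, Error bounds of regularized gap functions for polynomial variational inequalities, arXiv:2003.10327.
7. K. Etessami, M. Yannakakis, On the complexity of Nash equilibria and other fixed points, *SIAM J. Comput.*, 2010.
8. F. Facchinei, J.-S. Pang, *Finite-Dimensional Variational Inequalities and Complementarity Problems*, Springer, 2003.
9. M. Grötschel, L. Lovász, A. Schrijver, *Geometric Algorithms and Combinatorial Optimization*, Springer, 1988.
10. A. J. Hoffman, On approximate solutions of systems of linear inequalities, *J. Res. Nat. Bur. Standards*, 1952.
11. L. G. Khachiyan, A polynomial algorithm in linear programming, *Dokl. Akad. Nauk SSSR*, 1979.
12. M. K. Kozlov, S. P. Tarasov, L. G. Khachiyan, The polynomial solvability of convex quadratic programming, *USSR Comput. Math. Math. Phys.*, 1980.
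13. J. Kollár, An effective Łojasiewicz inequality for real polynomials, *Period. Math. Hungar.*, 1999.
14. G. Li, On the asymptotically well behaved functions and global error bound for convex polynomials, *SIAM J. Optim.*, 2010.
15. G. Li, Global error bounds for piecewise convex polynomials, *Math. Program.*, 2013.
16. Y. Li, S. Chen, Y. Jin, Certified benefit intervals for network changes under user equilibrium, arXiv preprint, November 2026.
17. O. L. Mangasarian, T.-H. Shiau, Error bounds for monotone linear complementarity problems, *Math. Program.*, 1986.
18. N. Megiddo, A monotone complementarity problem with feasible solutions but no complementary solutions, *Math. Program.*, 1977.
19. T.-S. Pham, C. H. Nguyen, Complementary problems with polynomial data, arXiv:1908.00332.
20. S. M. Robinson, Some continuity properties of polyhedral multifunctions, *Math. Program. Study*, 1981.
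21. R. T. Rockafellar, *Convex Analysis*, Princeton University Press, 1970.
22. A. Schrijver, *Theory of Linear and Integer Programming*, Wiley, 1986.
23. L. Slot, D. Steurer, M. Wiedmer, Hesse's redemption: efficient convex polynomial programming, arXiv:2511.03440.
24. T. Wang, J.-S. Pang, Global error bounds for convex quadratic inequality systems, *Optimization*, 1994.
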